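\documentclass[11pt, reqno]{article}
\usepackage[hmargin=1.0in,vmargin=1.0in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}

\DeclareMathOperator{\VCSP}{VCSP}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\opt}{opt}
\DeclareMathOperator*{\argmin}{argmin}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\adj}{\lessdot}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{example}{Example}
\newtheorem{problem}{Problem}


\begin{document}
\title{Maximum flows solve every tractable Max-CSP}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the problem of satisfying a maximum-weight set of constraints from a fixed
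language on a finite domain (Max-CSP). Every such problem is known to be NP-hard or solved
by a linear programming relaxation, and in general no faster method than linear programming
has been available. We show that network flows always suffice. For every language on the
tractable side, an instance with $m$ constraints and weights at most $W$ is solved exactly
by $O(\log(mW))$ maximum flow computations in networks with $O(m)$ arcs. Hence, on all
finite domains and for all arities, Max-CSP is either NP-hard or solvable in almost-linear
time, and the unweighted problem is either NP-hard or in RNC. The result persists in the
presence of arbitrary finite unary costs. The proof equips every tractable finite-valued
language with a notion of geodesic convexity and determines the structure of the convex
predicates.
\end{abstract}

\section{Introduction}

An instance of the \emph{valued constraint satisfaction problem} (VCSP) asks for an
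assignment of labels to variables that minimises a weighted sum of local cost functions.
The functions are drawn from a fixed set, the language. When they take only the values
$0$ and $1$, the task is to satisfy constraints of maximum total weight. This is the
\emph{maximum constraint satisfaction problem} (Max-CSP), which includes minimum cut,
Max-Cut and Max-$k$-Sat.

The boundary of tractability is now understood, and linear programming is the algorithm
behind it. Thapper and \v{Z}ivn\'y showed that a finite-valued language is solved by the
basic linear programming relaxation (BLP) or is NP-hard~\cite{tz16,ktz15}. They then showed
that one fixed level of the Sherali-Adams hierarchy solves all languages satisfying the
bounded width condition, thereby replacing a range of special-purpose
algorithms~\cite{tz15,tz17}. The remaining tractable languages are solved by the BLP
combined with an algorithm for feasibility~\cite{kkr17}.

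These results do not say how hard the tractable problems are. General linear programming is
P-complete, and its best algorithms need at least matrix multiplication time~\cite{cls21}.
Maximum flow, by contrast, can be computed in almost-linear time~\cite{flow23,wice26}, and
in RNC for small capacities~\cite{kuw86}. It is natural to ask whether tractable languages
ever need more than flows.

For Max-CSP, the answer has been known for particular languages. Minimum cuts solve the
tractable Boolean cases~\cite{creignou95} and the generalised $2$-monotone
predicates~\cite{ccjk05}. On three labels~\cite{jkk06}, and in the presence of all
fixed-value constraints~\cite{djkk08}, tractability is explained by submodularity on a
chain. Sums of such functions can be minimised by flows, by a theorem of Axiotis et
al.~\cite{akmsv21}. Krokhin and Larose treated diamonds and some other non-distributive
lattices using submodular function minimisation~\cite{kl08}. Already on four labels,
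however, there are tractable languages that are not submodular on any lattice~\cite{jkt11}.
On larger domains no list of the tractable languages is known.

\subsection{Contributions}

Our main result, Theorem~\ref{thm:main}, answers the question for every Max-CSP. If the
language is on the tractable side of the dichotomy, then an instance with $m$ constraints
and weights at most $W$ is solved by $O(\log(mW))$ maximum flow computations in networks of
linear size. The reduction is deterministic, and the language may also contain arbitrary
finite-valued unary functions. This gives a dichotomy between almost-linear time and
NP-hardness and, for polynomially bounded weights, a dichotomy between RNC and NP-hardness
(Corollary~\ref{cor:dichotomy}). Minimum cut is itself a Max-CSP, so the running time is
within a polylogarithmic factor of the best that any general algorithm could achieve.

The proof has three parts. Section~\ref{sec:geometry} builds a simplicial complex on the
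domain such that all cost functions are convex along geodesics. This applies to every
tractable finite-valued language. Convexity is a local property, so the construction yields
convex functions that need not be expressible in the language.
Section~\ref{sec:predicates} uses this freedom to analyse predicates. Every predicate has
tight lower bounds that are sums of convex unary functions, and the tuples on which such a
bound is attained are described by implications. Section~\ref{sec:algorithm} maintains a
dual solution of the BLP made of these bounds. One maximum flow through the implications
closes a constant fraction of the duality gap. It may destroy convexity, and we restore
convexity by local steps.

Several ideas come from earlier work. The orientation of two-element subdomains in
Lemma~\ref{lem:sorting} follows~\cite{kz13,tz16}. The view of tractable VCSPs as convex
minimisation on a complex is due to Hirai~\cite{hirai16}. Lemma~\ref{lem:corners} extends
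the description of $0$--$1$ Monge matrices used in~\cite{djkk08}. Improving a dual solution
by propagation is the principle of virtual arc consistency~\cite{werner07,cooper10}, and
approximating a residual problem by a cut problem is the method of~\cite{akmsv21}.

We do not obtain the same conclusion for all finite-valued languages. The analysis in
Section~\ref{sec:predicates} needs the non-unary functions to take only two values.

\section{Preliminaries}

\subsection{Valued CSPs}

Let $D$ be a finite set of \emph{labels}. A \emph{weighted relation} of arity $r$ is a
function $\phi:D^r\to\Q$. A \emph{predicate} is a function with values in $\{0,1\}$, where
$0$ means that the constraint is satisfied. A \emph{language} $\Gamma$ is a finite set of
weighted relations.

\begin{definition}
An instance of $\VCSP(\Gamma)$ is a function $I(x)=\sum_{c=1}^m w_c\,\phi_c(x_c)$, where
$\phi_c\in\Gamma$, the weight $w_c\le W$ is a positive integer, and $x_c$ is a tuple of
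variables. Every variable occurs in some $x_c$. The goal is to find an assignment attaining
the minimum $\opt(I)$.
\end{definition}

\begin{definition}
A language is of \emph{Max-CSP type} if each of its members is unary or is a predicate.
\end{definition}

We write $\one_S$ for the indicator function of a set $S$. For a distribution $\mu$, we
write $\mu(f)$ for the expectation of $f$ and $\mu(S)$ for the mass of $S$. The point mass
at $x$ is $\delta_x$.

\subsection{Fractional Polymorphisms and Cores}

Operations $g:D^2\to D$ act on tuples coordinatewise. A distribution $\omega$ on such
operations \emph{improves} $f:D^n\to\R$ if
$2\,\E_{g\sim\omega}f(g(x,x'))\le f(x)+f(x')$ for all $x,x'$. It is \emph{symmetric} if
$g(a,b)=g(b,a)$, and \emph{idempotent} if $g(a,a)=a$, for all $g$ in its support. The
improved functions are closed under non-negative combinations and under minimising out
variables. If $\omega$ is idempotent, they are also closed under fixing variables. The
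minimisers of an improved function are closed under every operation in $\supp\omega$.

\begin{definition}\label{def:symmetric}
A language $\Gamma$ is \emph{symmetric} if there is $D'\subseteq D$ with the following
properties.
\begin{enumerate}[(i)]
\item Every instance has an optimal assignment with values in $D'$.
\item There are functions $u_a:D'\to\Q$ with $\argmin u_a=\{a\}$, for $a\in D'$, and a
symmetric idempotent $\omega$ on $D'$ that improves every $u_a$ and the restriction to $D'$
of every member of $\Gamma$.
\end{enumerate}
\end{definition}

The next statement is the finite-valued dichotomy. The set $D'$ is the domain of a core of
$\Gamma$, and the functions $u_a$ come from~\cite{hkp14}.

\begin{theorem}[\cite{tz16}]\label{thm:tz}
If $\Gamma$ is not symmetric, then $\VCSP(\Gamma)$ is NP-hard.
\end{theorem}

From now on we fix a symmetric language $\Gamma$ and assume that $D'=D$.

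\section{Geodesics and Convexity}\label{sec:geometry}

\subsection{Sorting}

A distribution $\rho$ on pairs $(g_1,g_2)$ of binary operations \emph{improves} $f$ if
\[
\E\,[f(g_1(x,x'))+f(g_2(x,x'))]\le f(x)+f(x')\qquad\text{for all }x,x'.
\]

\begin{lemma}\label{lem:sorting}
There are a linear order on $D$, a function $p:D\to\R$, and a distribution $\rho$ improving
$\Gamma$ and all $u_a$, such that every $(a,b)\in D^2$ satisfies one of the following:
\begin{enumerate}[(i)]
\item $g_1(a,b)=\min(a,b)$ and $g_2(a,b)=\max(a,b)$ with probability one;
\item $\E\,[p(g_1(a,b))+p(g_2(a,b))]<p(a)+p(b)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Call a two-element subset of $D$ an \emph{edge} if it is the set of minimisers of a positive
combination of the $u_a$. Consider the polyhedron generated by the points
$(u_a(x))_{a\in D}$, $x\in D$, and the non-negative orthant. Each of these points is a
vertex, and the bounded edges of a polyhedron connect its vertices. So the edges form a
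connected graph on $D$. Fix $g\in\supp\omega$, and write each edge as $e=\{e^-,e^+\}$ with
$g(e^-,e^+)=e^+$.

Every binary function $h$ improved by $\omega$ is submodular on every product $e\times f$ of
edges. Otherwise we could add non-negative multiples of the $u_a$ to $h$ so that its
minimisers are exactly $(e^-,f^+)$ and $(e^+,f^-)$, and this set is not closed under $g$.
Fixing variables shows that functions of any arity improved by $\omega$ are submodular on
products of edges.

Call $(g_1,g_2)$ \emph{admissible} if, for each edge $e$, it maps both orderings of $e$ to
$(e^-,e^+)$. We claim that some distribution $\rho$ on admissible pairs improves $\Gamma$
and all $u_a$. If not, Farkas' lemma gives a non-negative combination $F(g)$ of terms
$\phi(g(x,x'))$, with $\phi$ among these functions, such that
$F(g_1)+F(g_2)>F(\pi_1)+F(\pi_2)$ for all admissible pairs. Here $\pi_1,\pi_2$ are the
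projections. Regard $F$ as a function of the variables $g(a,b)$. Minimise out those for
which $\{a,b\}$ is not an edge, and restrict the others to their edges. The result is a
submodular function on a Boolean cube, in which $\pi_1$ and $\pi_2$ are opposite vertices.
The bottom and the top of the cube extend to an admissible pair that contradicts the
inequality. This proves the claim. The operations in $\rho$ are idempotent, since $\rho$
improves every $u_a$.

Let $u$ be the sum of all $u_a$ and of all unary functions obtained from members of $\Gamma$
by fixing variables. A \emph{feature} is a function
$x\mapsto\phi(x,e^-,w)-\phi(x,e^+,w)$, where $\phi\in\Gamma$, $e$ is an edge, $w$ is a
tuple of labels, and the arguments of $\phi$ are taken in any order. Let $d(x)$ be the
vector of all features of $x$.

Fix $(a,b)$ and abbreviate $g_i(a,b)$ to $g_i$. Suppose that
$\E[u(g_1)+u(g_2)]=u(a)+u(b)$. The same equality then holds for each summand of $u$, and
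hence for $d$. Apply $\rho$ to the tuples $(a,e^+,w)$ and $(b,e^-,w)$, and subtract the
equality for $\phi(\cdot,e^+,w)$. This gives $\E\,d(g_1)\le d(b)$, and likewise
$\E\,d(g_1)\le d(a)$. Thus
\[
\E\,d(g_1)=(d(a)\wedge d(b))-z,\qquad \E\,d(g_2)=(d(a)\vee d(b))+z
\]
for some $z\ge0$, with coordinatewise minimum and maximum. For the strictly convex function
$\Psi(v)=\|v\|_2^2+(\sum_iv_i)^2$, we obtain
\[
\E[\Psi(d(g_1))+\Psi(d(g_2))]\ \ge\ \Psi(d(a)\wedge d(b))+\Psi(d(a)\vee d(b))
\ \ge\ \Psi(d(a))+\Psi(d(b)).
\]
Call $(a,b)$ \emph{stable} if equality holds for $u$ and throughout this line. In that case
$d(a)$ and $d(b)$ are comparable, and almost surely $d(g_1)$ is the smaller and $d(g_2)$ the
larger. For large $\Lambda$, the function $p=\Lambda u-\Psi\circ d$ satisfies (ii) on all
pairs that are not stable.

Order $D$ linearly so that the sum of the entries of $d$ is non-decreasing. On stable pairs,
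redefine $(g_1,g_2)$ to be $(\min,\max)$. This replaces labels by labels with the same
features. If $d(x)=d(x')$, then $\phi(x,w)-\phi(x',w)$ does not depend on $w$, because the
edges connect $D$. So making the replacement in one coordinate changes
$\phi(g_1(\cdot))+\phi(g_2(\cdot))$ by $f(a)+f(b)-f(g_1)-f(g_2)$, for a summand $f$ of $u$.
This has expectation zero, and the same applies to the $u_a$. Hence the new distribution
still improves $\Gamma$ and all $u_a$.
\end{proof}

We fix this $\rho$, identify $D$ with $\{1,\dots,|D|\}$, and order $D^n$ coordinatewise.
From now on, ``improved'' refers to $\rho$. The \emph{move} of $x,x'\in D^n$ is the signed
measure
\[
\delta_x+\delta_{x'}-\E[\delta_{g_1(x,x')}+\delta_{g_2(x,x')}].
\]
For distributions on $D^n$, write $\nu\preceq\mu$ if $\mu-\nu$ is a non-negative combination
of moves. By Farkas' lemma, this holds exactly when $\nu(f)\le\mu(f)$ for all improved $f$.

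For large $\Lambda$, the function $P(x)=\Lambda\sum_ip(x_i)-(\sum_ix_i)^2$ is positive on
every non-zero move, and the move of two incomparable tuples is non-zero. Therefore
$\preceq$ is a partial order, and the improved functions span $\R^{D^n}$.

\begin{definition}
A \emph{point} is a $\preceq$-minimal distribution on $D^n$. A \emph{simplex} is the support
of a point. Distinct tuples $x,x'$ are \emph{adjacent} if $\{x,x'\}$ is a simplex. We write
$x\adj x'$ if they are adjacent and $x\le x'$.
\end{definition}

If $\mu$ is not minimal, then neither is any distribution whose support contains
$\supp\mu$. So every distribution supported in a simplex is a point, and the points form a
closed set. Every simplex is a chain. Every $\delta_x$ is a point, by the properties of the
$u_a$.

\subsection{Geodesics}

\begin{definition}
A \emph{geodesic} is a map $t\mapsto\gamma_t$ from $[0,1]$ to the points of $D^n$ such that
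$t\mapsto\gamma_t(f)$ is convex for every improved $f$.
\end{definition}

A geodesic satisfies $\gamma_t\preceq(1-t)\gamma_0+t\gamma_1$. It is continuous on $(0,1)$
by convexity, and at the ends by this inequality and minimality. If both ends are supported
in one simplex, then it is a straight segment. Below, ``marginal'' means the marginal on the
first $k$ coordinates.

\begin{lemma}\label{lem:lift}
\begin{enumerate}[(a)]
\item Let $\mu$ be a distribution on $D^{k+l}$ with marginal $\mu'$. The marginals of the
distributions $\nu\preceq\mu$ are exactly the distributions $\nu'\preceq\mu'$. Hence
marginals of points are points, and marginals of geodesics are geodesics.
\item Let $\gamma$ be a geodesic of $D^k$, and let $\nu_0,\nu_1$ be points of $D^{k+l}$ with
marginals $\gamma_0,\gamma_1$. Then some geodesic from $\nu_0$ to $\nu_1$ has marginal
$\gamma$. In particular (take $k=0$), any two points are joined by a geodesic.
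\end{enumerate}
\end{lemma}

\begin{proof}
(a) The marginal of a move is a move. Conversely, write $\mu'-\nu'$ as a combination of
moves. Given distributions $q_a$ on $D^l$, for $a\in D^k$, lift the move of $a,a'$ to the
expected move of $(a,b),(a',b')$, where $b\sim q_a$ and $b'\sim q_{a'}$. Consider the measure
consisting of $\mu$ and the outputs of the lifted moves. Its mass over $a$ is $\nu'(a)$ plus
the mass that the moves consume at $a$, independently of $q$. Let $q'_a$ be its conditional
distribution over $a$, or $q_a$ if that mass is zero. By Brouwer's theorem, $q'=q$ for some
$q$. Subtracting the lifted moves from $\mu$ then leaves the distribution
$\nu(a,b)=\nu'(a)q_a(b)$.

(b) Fix $N$ and consider sequences $\mu_0=\nu_0,\mu_1,\dots,\mu_N=\nu_1$ in which $\mu_j$
has marginal $\gamma_{j/N}$. For $0<j<N$, let $M_j$ be the set of minimisers of $\mu(P)$
among the $\mu\preceq(\mu_{j-1}+\mu_{j+1})/2$ with marginal $\gamma_{j/N}$. This linear
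program is feasible by (a), so $M_j$ is non-empty and convex, and it depends upper
semicontinuously on the sequence. Its members are points, because $\gamma_{j/N}$ is a point.
By Kakutani's theorem, some sequence has $\mu_j\in M_j$ for all $j$. Then $j\mapsto\mu_j(f)$
is convex for each improved $f$. Bounded convex functions have pointwise convergent
subsequences, and the convergence is locally uniform on $(0,1)$. Letting $N\to\infty$ gives
the required geodesic.
\end{proof}

\begin{definition}
A set $A\subseteq D^n$ is \emph{closed} if every geodesic whose ends are supported in $A$
stays in $A$. A function $f$ is \emph{convex} on a closed set $A$ if
$t\mapsto\gamma_t(f)$ is convex for every geodesic $\gamma$ in $A$. It is \emph{modular} if
$f$ and $-f$ are convex.
\end{definition}

All members of $\Gamma$ are convex. Simplices, products and intersections of closed sets,
and sets of minimisers of convex functions are closed. A convex function remains convex when
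dummy variables are added.

\begin{lemma}\label{lem:calculus}
Let $A$ and $B$ be non-empty closed sets.
\begin{enumerate}[(a)]
\item Every distribution $\mu$ has a \emph{barycentre}. This is a point $\nu$ such that,
whenever $A\supseteq\supp\mu$, we have $\supp\nu\subseteq A$ and $\nu(f)\le\mu(f)$ for all
$f$ convex on $A$.
\item If $f$ is convex on $A\times B$, then $a\mapsto\min_{b\in B}f(a,b)$ is convex on $A$.
In particular, so is $f(\cdot,b)$ for each $b\in B$.
\item If $f$ is convex on $A\times B$, $a\adj a'$ and $b\adj b'$, then
$f(a,b)+f(a',b')\le f(a,b')+f(a',b)$.
\item Let $f$ be convex on $A$, integer-valued, and with minimum $0$. Every $a$ with
$f(a)=1$ is adjacent to a zero of $f$. If $f$ is a predicate, then every maximal simplex of
$A$ contains a zero.
\item Let $f:A\to\R$. Suppose that for each simplex $\sigma\subseteq A$ there is a convex
$h$ such that $h=f$ on $\sigma$, and $h\le f$ on all simplices of $A$ containing $\sigma$.
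Then $f$ is convex.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Add the atoms of $\mu$ one at a time. At each step, move the current point along a
geodesic towards the new atom, by the proportion of mass that this atom contributes.

(b) Let $\gamma$ be a geodesic in $A$. Lift $\gamma_0$ and $\gamma_1$ to $A\times B$ by
choosing minimising values of $b$, and take barycentres. The marginals do not change, by
minimality. Now lift $\gamma$ by Lemma~\ref{lem:lift}(b) and use the convexity of $f$ along
the lift. The same argument applies to every segment of $\gamma$.

(c) Both marginals of a geodesic from $(a,b')$ to $(a',b)$ are straight segments. Its
midpoint is supported on a chain, so it is uniform on $\{(a,b),(a',b')\}$.

(d) Let $\nu$ be a point with $f=1$ on its support, and let $\gamma$ be a geodesic from
$\nu$ to a zero of $f$. For small $t>0$, we have $\gamma_t(f)<1$ and
$\supp\gamma_t\supseteq\supp\nu$. Both statements follow.

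(e) Let $\gamma$ be a geodesic in $A$, let $0<t_0<1$, and put $\sigma=\supp\gamma_{t_0}$.
For $t$ near $t_0$, the support of $\gamma_t$ contains $\sigma$. So
$\gamma_t(f)\ge\gamma_t(h)$, with equality at $t_0$. A continuous function that has a local
supporting line at every interior point is convex.
\end{proof}

\section{Convex Predicates}\label{sec:predicates}

\begin{definition}
Let $A$ be closed. A set $S\subseteq A$ is a \emph{cap} of $A$ if $\one_S$ is convex on $A$,
and a \emph{split} if $\one_S$ is modular. It is an \emph{up-set} if $a\in S$ and
$a\adj a'\in A$ imply $a'\in S$. \emph{Down-sets} are defined dually.
\end{definition}

The complement of a cap is closed. By Lemma~\ref{lem:calculus}(d), if this complement is
non-empty, then every element of the cap is adjacent to it.

\subsection{Corners}

Let $\psi$ be a convex predicate on $A\times B$, where $A$ and $B$ are non-empty closed
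sets. We view $\psi$ as a matrix. Let $H\subseteq A$ be the set of \emph{full} rows, those
on which $\psi\equiv1$, and let $H'\subseteq B$ be the set of full columns. Both are caps,
by Lemma~\ref{lem:calculus}(b). A cell $(a,b)$ is \emph{inner} if $\psi(a,b)=1$, $a\notin H$
and $b\notin H'$.

For an inner cell $(a,b)$, there is $a'$ adjacent to $a$ with $\psi(a',b)=0$, and there is
$b'$ adjacent to $b$ with $\psi(a,b')=0$. By Lemma~\ref{lem:calculus}(c), any such $a'$ and
$b'$ lie in opposite directions. We call the cell \emph{positive} if always $a'\adj a$ and
$b\adj b'$. Otherwise the reverse always holds, and the cell is \emph{negative}. Join two
cells of the same sign if they agree in one coordinate and are adjacent in the other. A
\emph{corner} is a connected component of the resulting graph.

\begin{lemma}\label{lem:corners}
The following statements hold, as do their transposes.
\begin{enumerate}[(a)]
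\item Every corner is a product $U\times V$. If it is positive, then $U$ is an up-set and
$V$ is a down-set. If it is negative, the reverse holds.
\item A product of two simplices meets at most one corner of each sign.
\item The top row of a maximal simplex of $A$ has no negative cell, and its bottom row has
no positive cell. (In the transpose, the two signs are exchanged.)
\item If the corners $U_1\times V_1,\dots,U_k\times V_k$ meet a common column, then
$H\cup U_1\cup\dots\cup U_k$ is a cap.
\end{enumerate}
\end{lemma}

\begin{proof}
By symmetry we may consider positive cells. Let $(a,b)$ be positive, with $b\adj b'$ and
$\psi(a,b')=0$. If $a\adj a'$, then Lemma~\ref{lem:calculus}(c) gives $\psi(a',b)=1$ and
$\psi(a',b')=0$, so $(a',b)$ is positive. Thus positivity is preserved by moving up in the
first coordinate and, similarly, down in the second. This gives (b), since each positive
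cell in a product of simplices is connected to the cell formed by the top row and the bottom
column.

For (a), we show that if $(a,b)$, $(a',b)$ and $(a,b')$ are positive, with $a'$ adjacent to
$a$ and $b'$ adjacent to $b$, then $(a',b')$ is positive. Only the case $a'\adj a$,
$b\adj b'$ is new. Extend $\{a',a\}$ to a maximal simplex. It contains some $a''$ with
$\psi(a'',b')=0$, and any such $a''$ satisfies $a''\adj a$. If $a''\ge a'$, then
$\psi(a'',b)=1$, and Lemma~\ref{lem:calculus}(c) fails on $\{a'',a\}\times\{b,b'\}$. So
every such $a''$ lies strictly below $a'$, and $(a',b')$ is positive. It follows that the
component of $b$ within row $a$ equals the component of $b$ within row $a'$. Hence corners
are products.

Statement (c) holds because a maximal simplex contains a zero of every column that is not
full.

For (d), we use Lemma~\ref{lem:calculus}(e). First let $k=1$, with $U_1\times V_1$ positive.
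If $\sigma$ misses $U_1$, take $h=\one_H$. Otherwise take $h=\psi(\cdot,b)$, where $b$ is
the bottom of a maximal simplex meeting $V_1$. Then $b\in V_1$, and column $b$ has no
negative cell. By (b), $h=\one_{H\cup U_1}$ on every simplex containing $\sigma$. Now let
$k$ be arbitrary and let $b$ be the common column. By (b), $\sigma$ meets at most two of the
sets $U_i$. If it meets none, take $h=\one_H$, and if it meets only $U_i$, take
$h=\one_{H\cup U_i}$. If it meets two, take $h=\psi(\cdot,b)$ and apply (b) again.
\end{proof}

\subsection{Lower Bounds by Caps}

A \emph{block} is a product $S\times S'$ on which $\psi\equiv1$. Equivalently,
$\one_S(a)+\one_{S'}(b)-1\le\psi(a,b)$ for all $a,b$. The following blocks and their
transposes are called \emph{standard}:
\begin{enumerate}[(B1)]
\item $H\times B$;
\item $(H\cup U_1)\times(H'\cup V_1)$, for a corner $U_1\times V_1$;
\item $(H\cup U_1\cup U_2)\times(H'\cup(V_1\cap V_2))$, for a positive corner
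$U_1\times V_1$ and a negative corner $U_2\times V_2$ such that $V_1\cap V_2\neq\emptyset$
and some simplex meets both $U_1$ and $U_2$.
\end{enumerate}

\begin{lemma}\label{lem:blocks}
Both sides of a standard block are caps. For every point $\nu$ of $A\times B$, with
marginals $\nu_A$ and $\nu_B$, some standard block $S\times S'$ satisfies
$\nu(\psi)=\nu_A(S)+\nu_B(S')-1$.
\end{lemma}

\begin{proof}
Lemma~\ref{lem:corners}(d) covers all sides except $H'\cup(V_1\cap V_2)$, for which we use
Lemma~\ref{lem:calculus}(e). On a simplex missing $V_1\cap V_2$, take $h=\one_{H'}$.
Otherwise take $h=\min(\psi(a_1,\cdot),\psi(a_2,\cdot))$, where $a_1\in U_1$ is the top and
$a_2\in U_2$ the bottom of a maximal simplex meeting $U_1$ and $U_2$. This function is
convex because $\{a_1,a_2\}$ is closed. It agrees with the indicator of
$H'\cup(V_1\cap V_2)$ on the relevant simplices, by Lemma~\ref{lem:corners}(b) and (c).

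The supports $\sigma$ and $\sigma'$ of $\nu_A$ and $\nu_B$ are chains, and $\nu$ is the
monotone coupling of its marginals. By Lemma~\ref{lem:calculus}(c), this coupling minimises
the expectation of $\psi$. By the max-flow min-cut theorem, there is therefore a block
$S_0\times S_0'\subseteq\sigma\times\sigma'$, possibly with an empty side, such that
$\nu(\psi)=\nu_A(S_0)+\nu_B(S_0')-1$. It suffices to find a standard block with
$S\supseteq S_0$ and $S'\supseteq S_0'$.

If $S_0\subseteq H$ or $S_0'\subseteq H'$, use (B1) or its transpose. Otherwise
$(S_0\setminus H)\times(S_0'\setminus H')$ is covered by at most one corner of each sign. If
one corner suffices, use (B2). If two rectangles are needed to cover a product, then both
meet all its columns or both meet all its rows. In this case use (B3) or its transpose.
\end{proof}

\begin{definition}
A \emph{cap box} of a predicate $\phi:D^r\to\{0,1\}$ is a product $S_1\times\dots\times S_r$
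of caps of $D$ on which $\phi\equiv1$. Its \emph{bound} is the function
$\sum_i\one_{S_i}(x_i)-(r-1)$, which is at most $\phi$.
\end{definition}

\begin{lemma}\label{lem:dominate}
Let $\phi$ be a convex predicate on $D^r$, and let $Z=Z_1\times\dots\times Z_r$ be a product
of non-empty closed sets. Suppose that $y=\sum_iy_i(x_i)\le\phi$ on $Z$, where each $y_i$ is
rational and modular on $Z_i$. Then some rational convex combination of bounds of cap boxes
is at least $y$ on $Z$. The same holds for a convex predicate defined on $Z_1\times Z_2$,
with its standard blocks in place of cap boxes.
\end{lemma}

\begin{proof}
For every point $\nu$ of $D^r$, some cap box has a bound $y^*$ with $\nu(y^*)=\nu(\phi)$.
This is clear for $r=1$. For larger $r$, apply Lemma~\ref{lem:blocks} with $A=D$ and
$B=D^{r-1}$, and then apply induction to the convex predicate $\one_{S'}$.

Now let $\mu$ be a distribution on $Z$, with barycentre $\nu$, and choose $y^*$ for $\nu$.
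As $y^*$ is convex and $y$ is modular,
\[
\mu(y^*)\ge\nu(y^*)=\nu(\phi)\ge\nu(y)=\mu(y).
\]
The minimax theorem gives the first statement. The second is proved in the same way, using
Lemma~\ref{lem:blocks} directly.
\end{proof}

\subsection{Tight Tuples}

Let $R\subseteq Z_1\times\dots\times Z_r$, where the $Z_i\subseteq D$ are closed. A
\emph{clause} of $R$ consists of coordinates $i\neq j$, a cap $U$ of $Z_i$ that is an
up-set, and a cap $V$ of $Z_j$ that is a down-set, such that no $x\in R$ has $x_i\in U$ and
$x_j\in V$. A tuple that has both properties \emph{violates} the clause.

\begin{proposition}\label{prop:clauses}
Let $\phi$ be a convex predicate on $Z=Z_1\times\dots\times Z_r$, let $S_i$ be a split of
$Z_i$, and let $k$ be an integer. Suppose that $s=\phi-\sum_i\one_{S_i}(x_i)+k$ is
non-negative on $Z$ and that its zero set $R$ projects onto every $Z_i$. Then every
$t\in Z\setminus R$ violates a clause of $R$.
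\end{proposition}

\begin{proof}
\emph{Reduction to two coordinates.}
If $S_i\neq\emptyset$, then $\min_{x_i}(\phi-\one_{S_i})=\min_{x_i\in S_i}\phi-1$, and $S_i$
is closed. So minimising $s$ over the coordinates outside a set $J$ gives a convex function
of the same form, $s_J=\phi_J-\sum_{j\in J}\one_{S_j}+k_J$, where $\phi_J$ is a convex
predicate. Choose a minimal $J$ with $s_J(t)>0$. Then $|J|\ge2$, and $s_J$ can be brought to
zero by changing any one coordinate of $t$ in $J$.

If $s_J(t)=1$, each such change can be made to an adjacent label. By
Lemma~\ref{lem:calculus}(c), any two of these changes go in opposite directions, so $|J|=2$.
If $s_J(t)\ge2$, each change must lower $\phi_J$ and enter $S_j$. Hence $s_J(t)=2$ and
$k_J=1$. At a tuple of $\prod_jS_j$ we then have $0\le s_J\le2-|J|$, so again $|J|=2$.

We may thus assume that $s=\psi-\one_S-\one_{S'}+k$ on $A\times B$, and that $t=(a,b)$. We
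call a rectangle a clause if it misses $R$ and its sides are caps, one an up-set and the
other a down-set.

Suppose first that $\one_S$ or $\one_{S'}$ is constant. Since $s\ge0$ and every row and
column contains a zero, $s$ is then a convex predicate without full rows or columns. The
corner of $s$ containing $t$ is a clause, by Lemma~\ref{lem:corners}.

So let both splits be non-trivial. A cell of $S\times S'$ shows that $k\ge1$, and a zero in
a row outside $S$ shows that $k\le1$. Thus $R$ consists of the block $S\times S'$ and of the
zeros of $\psi$ that lie in exactly one of $S\times B$ and $A\times S'$. From here on,
corners and the sets $H,H'$ are those of $\psi$.

By Lemma~\ref{lem:dominate}, some convex combination of the bounds of standard blocks lies
between $\one_S+\one_{S'}-1$ and $\psi$. These two functions agree on $R$, which meets every
row and column. So the combination equals $\one_S+\one_{S'}-1$, and each block in it equals
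$S\times S'$. Up to transposition, $S\times S'$ therefore has the form (B2) or (B3). Put
$V_i^+=H'\cup V_i$.

\smallskip\noindent
\emph{Claim. Each $V_i^+$ is a split. In case} (B3) \emph{we have $H'=\emptyset$ and
$V_1\cup V_2=B$. If $H\neq\emptyset$ or $H'=\emptyset$, then $V_i^+$ is monotone in the same
direction as $V_i$.}

In case (B3), a full column would be adjacent to an element of $V_1\cap V_2$, by
Lemma~\ref{lem:calculus}(d) applied in the closed set $S'$. It would then belong to the
down-set $V_1$ or to the up-set $V_2$, which is impossible. So $H'=\emptyset$. Similarly,
every column outside the split $S'$ is adjacent to $V_1\cap V_2$, so $V_1\cup V_2=B$. The
convex functions $\one_{V_1}$ and $\one_{V_2}$ have the modular sum $1+\one_{S'}$, so both
are modular.

In case (B2), $V_1^+=S'$ is a split. Suppose that $H$ and $H'$ are non-empty and, say, that
$V_1$ is a down-set. If $S'$ is not a down-set, there are $b_0\notin S'$ and $b_1\in H'$
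with $b_0\adj b_1$. By Lemma~\ref{lem:calculus}(c), the zeros of $\psi$ in column $b_0$ form
a down-set. This column has a zero in $S$, since it meets $R$. Working in the closed set
$S$, we see that a full row $a_1$ is adjacent to such a zero $a_0$, and $a_0\in U_1$. Now
$a_1\adj a_0$ would make $\psi(a_1,b_0)=0$, while $a_0\adj a_1$ would put $a_1$ in the
up-set $U_1$. Both are impossible, and the claim follows.

\smallskip\noindent
\emph{Two families of clauses.}
If $H\neq\emptyset$ or $H'=\emptyset$, then
\[
N_i=(A\setminus U_i)\times(B\setminus V_i^+)
\]
is a clause. Indeed, $A\setminus U_i$ is the disjoint union of the caps $A\setminus S$ and
$S\setminus U_i$. A cell of $R$ with its column outside $V_i^+$ is a zero of $\psi$ with its
row in $S$. That row is neither full nor, in case (B3), a row of the other corner, so it
lies in $U_i$. By transposition, in case (B2) the rectangle
$N'=(A\setminus S)\times(B\setminus V_1)$ is a clause if $H'\neq\emptyset$ or $H=\emptyset$.

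Assume that $t$ lies in none of these clauses. If $b\notin S'$, choose $i$ with
$b\notin V_i^+$. Then $a\in U_i$: either $N_i$ is a clause, or we are in case (B2) with
$S=U_1$ and $N'$ is a clause. If $b\in S'$, then $a\notin S$, and $b\notin H'$ because of
$N'$. In case (B2), the second situation is the transpose of the first. So two cases remain.
In both, $\psi(t)=1$ and $t$ is inner. Let $U\times V$ be its corner.

\smallskip\noindent
\emph{Case 1: the block has the form} (B3)\emph{, $a\notin S$ and $b\in V_1\cap V_2$.}
The three corners are distinct and meet column $b$, so $U\cap S=\emptyset$. By
Lemma~\ref{lem:corners}(d), $\one_U=\one_{S\cup U}-\one_S$ is convex. Also $V$ is a cap, as
$H'=\emptyset$. Hence $U\times V$ is a clause.

\smallskip\noindent
\emph{Case 2: $a\in U_i$ and $b\notin V_i^+$.}
The corners $U\times V$ and $U_i\times V_i$ are distinct and meet row $a$. So $V$ misses
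$V_i^+\supseteq S'$, and $U\times V$ misses $R$. The function
$\one_V=\one_{V_i^+\cup V}-\one_{V_i^+}$ is convex. If $H=\emptyset$, then $U$ is a cap and
we are done.

Otherwise $N_i$ is a clause; say $V_i^+$ is a down-set and $U_i$ is an up-set. The column
$b$ is adjacent to an element of $V_i^+$, which must lie below it. So $V$ is not a down-set.
Therefore $V$ is an up-set and $U$ is a down-set. Put $U^+=(A\setminus U_i)\cup U$. This is
a down-set, and $U^+\times V\subseteq N_i\cup(U\times V)$ misses $R$. The caps
$A\setminus U_i$ and $H\cup U$ are contained in $U^+$. On each simplex, one of them
coincides with $U^+$, because two down-sets of a chain are nested. By
Lemma~\ref{lem:calculus}(e), $U^+$ is a cap. So $U^+\times V$ is a clause containing $t$.
\end{proof}

\section{The Flow Algorithm}\label{sec:algorithm}

In this section $\Gamma$ is symmetric and of Max-CSP type. The letter $K$ denotes constants
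that depend only on $\Gamma$. Everything defined in Sections~\ref{sec:geometry}
and~\ref{sec:predicates} enters the algorithm through finite tables that also depend only on
$\Gamma$.

\subsection{Dual Solutions}

A \emph{type} for an $r$-ary $\phi\in\Gamma$ consists of functions $y_i:D\to\Q$ and
non-empty closed sets $T_i\subseteq D$, for $1\le i\le r$. We require that
$y(x)=\sum_iy_i(x_i)\le\phi(x)$ on $D^r$ and that $y_i$ is convex on $T_i$. We use the
following finite set of types.

\emph{Pure} types have $T_i=D$ for all $i$. For unary $\phi$, the only pure type is
$y=\phi$. For $r\ge2$, the pure types are the bounds of cap boxes, with the constant
absorbed in $y_1$. The \emph{default} type is $y=\phi$ for $r=1$, and the bound $y\equiv0$
of $\emptyset\times D^{r-1}$ for $r\ge2$.

A \emph{class} $\kappa$ is a pure type $y$ together with a product $Z$ of non-empty closed
sets $Z_i$ such that $y_i$ is modular on $Z_i$. On $Z$, the function $s=\phi-y$ is convex,
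non-negative and integer-valued. Put
\[
s_i(a)=\min\{s(x):x\in Z,\ x_i=a\},\qquad Z_i^*=\{a\in Z_i:s_i(a)=0\},
\]
and let $Z^*=\prod_iZ_i^*$. The \emph{clauses of $\kappa$} are those of the zero set of $s$
in $Z^*$; there are none if $Z^*$ is empty. By Proposition~\ref{prop:clauses}, every
$x\in Z^*$ with $s(x)>0$ violates one of them. Fix $K_0\ge1$ exceeding all values of all
functions $s$. Each class gives \emph{impure} types of two kinds, which we label by
$\kappa$.
\begin{itemize}
\item The \emph{unary type} has $T_i=Z_i$. Its $i$th function is $y_i+s_i/r$ on $Z_i$ and
$y_i-K_0$ elsewhere.
\item The \emph{clause type} of a clause $(i,U,j,V)$ has $T_l=Z_l^*$ for all $l$. It is
obtained from $y$ by adding $\one_U$ to $y_i$, subtracting $\one_{Z_j^*\setminus V}$ from
$y_j$, and subtracting $K_0$ from each $y_l$ outside $Z_l^*$.
\end{itemize}
Both are types. For a clause type, the total change on $Z^*$ is at most $1$, and it is
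positive only where the clause is violated, in which case $s\ge1$.

\begin{definition}
A \emph{state} of \emph{mass} $M$ consists of weights $\lambda_{c,\tau}\ge0$ on the types
$\tau$ of each constraint $c$, with $\sum_\tau\lambda_{c,\tau}=Mw_c$, and of numbers
$\ell_v$ for the variables, such that the \emph{slack}
\[
z_v(a)=\sum_{\tau,i}\Lambda_v(\tau,i)\,y_i^\tau(a)-\ell_v
\]
is non-negative. Here the \emph{load} $\Lambda_v(\tau,i)$ is the sum of $\lambda_{c,\tau}$
over the constraints whose $i$th variable is $v$. The \emph{value} of the state is
$\sum_v\ell_v$. The state is \emph{pure} if it uses only pure types. It is \emph{covered} if
$z_v(a)\ge\Lambda_v(\tau,i)$ whenever $a\notin T_i^\tau$.
\end{definition}

States can be added and scaled, and pure states are covered. A state of mass $1$ and value
$L$ is a dual solution of the BLP. For every assignment $x$, it satisfies
\begin{equation}\label{eq:gap}
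I(x)-L=\sum_vz_v(x_v)+\sum_{c,\tau}\lambda_{c,\tau}\,(\phi_c-y^\tau)(x_c)\ \ge\ 0.
\end{equation}

The next lemma is where convexity is used. A sum of convex functions can be nearly constant
only where each heavy summand is modular.

\begin{lemma}\label{lem:levels}
There is $\varepsilon_0>0$ with the following property. In a covered state, for all
$v,\tau,i$, there is a closed set $Z_v(\tau,i)\subseteq T_i^\tau$, possibly empty, such that
$y_i^\tau$ is modular on it and $z_v\ge\varepsilon_0\Lambda_v(\tau,i)$ outside it.
\end{lemma}

\begin{proof}
Index the pairs $(\tau,i)$ by $j$. Suppose that the statement fails for
$\varepsilon_0=1,1/2,1/3,\dots$. We may assume that it always fails at the same index $j_0$,
and scale so that $\Lambda(j_0)=1$. Pass to a subsequence along which every load
$\Lambda(j)$ and every slack $z(a)$ converges in $[0,\infty]$. Let $Z=\{a:z(a)\to0\}$, and
let $J$ be the set of $j$ with $\Lambda(j)\not\to0$.

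The states are covered, so $Z$ lies in the closed set $T=\bigcap_{j\in J}T_j$. The function
$h=\sum_{j\in J}\Lambda(j)y_j-\ell$ is convex on $T$, and $h-z\to0$. Let $\gamma$ be a
geodesic whose ends are supported in $Z$. It stays in $T$, so
$0\le\gamma_t(z)\le\gamma_t(h)+o(1)\le o(1)$. Hence $\gamma$ stays in $Z$, and $Z$ is
closed. Moreover $\gamma_t(h)\to0$ for all $t$. Each summand of $h$ is convex along
$\gamma$, so the summand $y_{j_0}$ must be affine along $\gamma$. Thus $y_{j_0}$ is modular
on $Z$. Since $z$ is eventually bounded away from zero outside $Z$, this is a contradiction.
\end{proof}

We take $\varepsilon_0$ rational. The algorithm finds $Z_v(\tau,i)$ by trying all subsets of
$D$.

\begin{lemma}\label{lem:repair}
There is $\eta\in(0,1)$ such that a covered state can be transformed, in $O(m)$ arithmetic
operations, into a state of the same mass and value in which every impure weight has been
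multiplied by $1-\eta$.
\end{lemma}

\begin{proof}
Consider a constraint with weight $\lambda$ on an impure type $y$, and let $Z_i$ be the set
given by Lemma~\ref{lem:levels} at its $i$th variable. There are a convex combination $y^*$
of pure types and numbers $\alpha_i$ with $\sum_i\alpha_i=0$ such that
$y_i^*+\alpha_i\ge y_i$ on $Z_i$ for all $i$. If all $Z_i$ are non-empty, this follows from
Lemma~\ref{lem:dominate}, or is trivial when $r=1$. If some $Z_i$ is empty, take the default
type and use $\alpha_i$ to balance the sum. These choices come from a finite table.

Move weight $\eta\lambda$ from $y$ to $y^*$, and subtract $\eta\lambda\alpha_i$ from
$\ell_v$ at the $i$th variable $v$. The value is unchanged. The slack at $v$ does not
decrease on $Z_i$, and it decreases by at most $K\eta\lambda$ elsewhere. Do this for all
constraints and impure types at once. By Lemma~\ref{lem:levels}, the total decrease of
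$z_v(a)$ is at most $K\eta z_v(a)/\varepsilon_0$, which is at most $z_v(a)$ for small
$\eta$.
\end{proof}

\subsection{One Round}

Let $Y$ be a pure state of mass $1$, with value $L$ and slack $z$. A \emph{portion} is a
pair $(c,\tau)$ of positive weight $\lambda$. Lemma~\ref{lem:levels} gives a set $Z_i$ at
each of its variables. If one of these is empty, the portion is \emph{idle}. Otherwise it
determines a class $\kappa$. Let $\Lambda_v(\kappa,i)$ be the total weight of the portions
of class $\kappa$ whose $i$th variable is $v$.

Form a state $Y_1$ by moving weight $\varepsilon_1\lambda$ from each non-idle portion to the
unary type of its class. The constant $\varepsilon_1\le\varepsilon_0\eta/6$ is chosen so
small that the terms $-K_0$ use at most half of the slack; this is possible by
Lemma~\ref{lem:levels}. The value of $Y_1$ is $L$. For some constant $\varepsilon_2>0$, its
slack $z'$ satisfies
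\begin{equation}\label{eq:slack}
z'_v\ge z_v/2,\qquad
z'_v(a)\ge\varepsilon_2\Lambda_v(\kappa,i)\quad\text{for }a\notin Z_i^*.
\end{equation}
The second inequality follows from the first outside $Z_i$, and from $s_i\ge1$ on
$Z_i\setminus Z_i^*$.

We now define a network, using a small constant $\varepsilon_3\le\varepsilon_2$. Consider a
variable $v$ and a pair $(\kappa,i)$ with $\Lambda_v(\kappa,i)>0$. Create an \emph{exit}
node for each up-set $U$ that occurs at coordinate $i$ in a clause of $\kappa$. Create an
\emph{entry} node for each set $E=Z_i^*\setminus V$, where $V$ is a down-set that occurs at
coordinate $i$. At every variable, the source counts as an entry node with $E=D$, and the
sink counts as an exit node with $U=\emptyset$. There are two kinds of arcs.
\begin{itemize}
\item At each $v$, a \emph{variable arc} leads from each entry node $E$ to each exit node
$U$. Its capacity is $\varepsilon_3\min\{z'_v(a):a\in E\setminus U\}$, or $\infty$ if
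$E\subseteq U$.
\item For each non-idle portion and each clause $(i,U,j,V)$ of its class, a \emph{clause
arc} of capacity $\varepsilon_3\lambda$ leads from the exit node $U$ at its $i$th variable
to the entry node $Z_j^*\setminus V$ at its $j$th variable.
\end{itemize}
The network has $O(m)$ arcs. Its maximum flow value $F$ is finite, since the clause arcs
together with the arcs from the source to the sink form a cut.

\begin{lemma}\label{lem:flow}
A maximum flow yields a state $Y_2$ of mass $1$ and value $L+F$.
\end{lemma}

\begin{proof}
Start from $Y_1$. For each clause arc, move weight equal to its flow from the portion to the
corresponding clause type. For small $\varepsilon_3$ there is enough weight to move. Let
$f(E,U)$ be the flow on the variable arcs at $v$, and let $F_v$ be the part that leaves the
source. By flow conservation, the slack at $v$ changes by
\[
F_v+\sum_{E,U}f(E,U)\,(\one_U-\one_E),
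\]
apart from the terms $-K_0$. At a label $a$, the sum is at least $-K\varepsilon_3z'_v(a)$,
by the choice of capacities. The terms $-K_0$ contribute at least
$-K\varepsilon_3z'_v(a)/\varepsilon_2$, by~\eqref{eq:slack}. So for small $\varepsilon_3$ we
may raise $\ell_v$ by $F_v$.
\end{proof}

\begin{lemma}\label{lem:cut}
A minimum cut yields an assignment $x$ with $I(x)-L\le KF$.
\end{lemma}

\begin{proof}
Call a node \emph{reached} if it is on the source side of the cut. Fix $v$, and let
$\varepsilon_3\theta_v$ be the total capacity of the variable arcs at $v$ that are cut. For
each reached entry node $E$ and unreached exit node $U$, there is a label
$a(E,U)\in E\setminus U$ with $z'_v(a(E,U))\le\theta_v$.

Call $(\kappa,i)$ \emph{heavy} at $v$ if $\varepsilon_2\Lambda_v(\kappa,i)>\theta_v$.
By~\eqref{eq:slack}, all labels $a(E,U)$ lie in the closed set $Z=\bigcap Z_i^*$, where the
intersection is over the heavy pairs ($Z=D$ if there are none). In the rest of the
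construction, $E$ ranges over the source and the reached entry nodes of heavy pairs, and $U$
over the sink and the unreached exit nodes of heavy pairs. Within $Z$, all these sets are
up-sets, and the sets $U$ and $Z\setminus E$ are caps.

For every non-empty subset of $D$, fix once and for all a barycentre of the uniform
distribution on it. Given $U$, take the barycentre of the set of labels $a(E,U)$. It is
supported in the closed set $Z\setminus U$. It gives positive mass to each $E$, because
$Z\setminus E$ is a cap. So the top $b(U)$ of its support lies in every $E$ and not in $U$.
Next take the barycentre of the set of labels $b(U)$. It is supported in the closed set
$Z\cap\bigcap E$, and it gives mass less than $1$ to each cap $U$. So the bottom $x_v$ of
its support lies in $Z$, in every $E$, and in no $U$.

The function $z_v$ is convex and non-negative, as $Y$ is pure. The fixed barycentres have
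only finitely many atoms in all. Hence $z_v(x_v)\le K\theta_v$.

We evaluate~\eqref{eq:gap} for the state $Y$. Note that
$\sum_v\theta_v\le F/\varepsilon_3$, so the first sum is at most $KF$. Each portion
contributes at most $K\lambda$ to the second sum. The idle portions have total weight at
most $K\sum_vz_v(x_v)$, by Lemma~\ref{lem:levels}. The non-idle portions that fail to be
heavy at some coordinate have total weight at most $K\sum_v\theta_v$. The portions with a
cut clause arc have total weight at most $F/\varepsilon_3$.

For any other portion we have $x_c\in Z^*$. Consider one of its clauses $(i,U,j,V)$. If the
$i$th label of $x_c$ lies in $U$, then the exit node $U$ is reached. So the head of the
clause arc is reached, and the $j$th label lies outside $V$. Thus no clause is violated, and
the portion contributes zero by Proposition~\ref{prop:clauses}.
\end{proof}

The state $Y_2$ is not pure. We now make it pure while keeping a constant fraction of the
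gain.

\begin{lemma}\label{lem:purify}
For every constant $\xi>0$, we can compute from $Y_1$ and $Y_2$, in $O(m\log(mW))$
arithmetic operations, a pure state of mass $1$ and value at least $L+F/K-\xi$. Its weights
are multiples of $1/Q$, for an integer $Q=O(m)$ that depends only on $m$, $\xi$ and
$\Gamma$.
\end{lemma}

\begin{proof}
Put $\beta=1-\eta/2$ and $X_0=Y_2$. Let $X_{t+1}$ be the result of applying
Lemma~\ref{lem:repair} to $X_t+\beta^tY_1$. We must check that this state is covered. Its
slack is at least $\beta^tz'$.

A clause type of class $\kappa$ has load at most
$(1-\eta)^t\varepsilon_3\Lambda_v(\kappa,i)$. By~\eqref{eq:slack}, this is at most
$\beta^tz'_v(a)$ for $a\notin Z_i^*$. The unary type of $\kappa$ has load at most
\[
\varepsilon_1\Lambda_v(\kappa,i)\Big((1-\eta)^t+\sum_{j\le t}(1-\eta)^{t-j}\beta^j\Big)
\le\frac{3\varepsilon_1}{\eta}\,\beta^t\Lambda_v(\kappa,i)
\le\frac{\varepsilon_0}{2}\,\beta^t\Lambda_v(\kappa,i),
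\]
and this is at most $\beta^tz'_v(a)$ for $a\notin Z_i$. So the state is covered.

The state $X_t$ has some mass $M\le1+2/\eta$ and value $ML+F$. Its total impure weight is at
most $K\beta^tmW$. Stop after $O(\log(mW))$ steps and divide by $M$. Round each pure weight
down to a multiple of $1/Q$, move all remaining weight to the default types, and reset each
$\ell_v$ to its largest admissible value. Moving a total weight of $\lambda$ lowers the
value by at most $K\lambda$, so the loss can be kept below $\xi$.
\end{proof}

\subsection{The Main Theorem}

\begin{theorem}\label{thm:main}
Let $\Gamma$ be a symmetric language of Max-CSP type. There is a deterministic algorithm
that finds an optimal assignment to any instance of $\VCSP(\Gamma)$ with $m\ge2$ constraints
and weights at most $W$, using
\begin{itemize}
\item $O(\log(mW))$ maximum flow computations, in networks with $O(m)$ arcs and integer
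capacities at most $(mW)^{O(1)}$, and
\item $O(m\log^2(mW))$ arithmetic operations on numbers of $O(\log(mW))$ bits.
\end{itemize}
\end{theorem}

\begin{proof}
Start with all weight on the default types, and with each $\ell_v$ as large as possible. The
gap $\Delta=\opt(I)-L$ is then at most $mW$. In each round, build $Y_1$ and the network,
compute a maximum flow, and apply Lemmas~\ref{lem:flow}, \ref{lem:cut} and~\ref{lem:purify}.

Let $K$ be a common constant for the last two lemmas. We have $\Delta\le I(x)-L\le KF$, so
the next gap is at most $(1-K^{-2})\Delta+\xi$. After $O(\log(mW))$ rounds,
$\Delta\le2K^2\xi$. By Lemma~\ref{lem:flow} and~\eqref{eq:gap}, $F\le\Delta$. So the
assignment found in the following round satisfies
\[
I(x)-\opt(I)\le KF\le2K^3\xi.
\]
The values of $I$ are multiples of a constant that depends only on $\Gamma$. For a small
enough constant $\xi$, this assignment is therefore optimal.

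All constants can be taken rational. At the start of a round the weights are multiples of
$1/Q$, so the capacities become integers after scaling by $O(m)$, and we use an integral
flow. Infinite capacities are replaced by a number exceeding the sum of the finite ones.
Each step in Lemma~\ref{lem:purify} adds $O(1)$ bits, and the weights are rounded at the end
of every round.
\end{proof}

\section{Consequences}

A maximum flow in a network with $m$ arcs and integer capacities at most $U$ can be computed
deterministically in time $m^{1+o(1)}\log^{O(1)}U$~\cite{flow23}. A recent preprint of Wice
gives a Las Vegas algorithm with expected time $m\log^{O(1)}(mU)$~\cite{wice26}. For
$U\le m^{O(1)}$, the problem is in RNC~\cite{kuw86}.

\begin{corollary}\label{cor:dichotomy}
Let $\Gamma$ be a language of Max-CSP type on any finite domain. Then either $\VCSP(\Gamma)$
is NP-hard, or all of the following hold.
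\begin{enumerate}[(a)]
\item It is solvable in deterministic time $m^{1+o(1)}\log^{O(1)}(2W)$.
\item By~\cite{wice26}, it is solvable in expected time $m\log^{O(1)}(mW)$.
\item For polynomially bounded weights, and in particular for unweighted instances, it is in
RNC.
\end{enumerate}
\end{corollary}

\begin{proof}
Parts (a) and (b) follow from Theorems~\ref{thm:tz} and~\ref{thm:main}. For (c), the
algorithm has $O(\log^2m)$ sequential steps. Each step other than a flow computation
consists of table look-ups and arithmetic at each constraint, and of sums at each variable.
A minimum cut is obtained from a maximum flow by reachability.
\end{proof}

In particular, no tractable unweighted Max-CSP is P-complete unless
$\mathrm{P}\subseteq\mathrm{RNC}$. The following examples relate the result to previously
studied languages.

\begin{example}
On $D=\{0,1\}$, take the predicate that is violated only by $(1,0)$, together with the two
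non-constant unary predicates. The resulting problem is minimum $s$--$t$ cut in directed
graphs. Any algorithm for all tractable Max-CSPs must therefore solve this problem.
\end{example}

\begin{example}
Let $D$ be any finite lattice, and let $\Gamma$ consist of submodular predicates and
submodular unary functions. Take $\omega$ uniform on $\{\wedge,\vee\}$, and let $u_a(x)$ be
the number of false statements among $x\le a$ and $x\ge a$. This shows that $\Gamma$ is
symmetric. So Theorem~\ref{thm:main} applies to all finite lattices, including the diamonds
of~\cite{kl08} and lattices that are not modular.
\end{example}

\begin{example}
The predicates with a $1$-defect chain multimorphism were solved in~\cite{jkt11} by nested
submodular and bisubmodular function minimisation. Being tractable, they fall on the
positive side of Corollary~\ref{cor:dichotomy} unless $\mathrm{P}=\mathrm{NP}$.
\end{example}

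\section{Conclusions}

We have shown that linear programming is never needed to solve a tractable Max-CSP exactly:
logarithmically many maximum flows suffice on every finite domain. The geometry of
Section~\ref{sec:geometry} is available for all tractable finite-valued languages. The
restriction to predicates enters through Lemma~\ref{lem:dominate}, which lets us work with
dual solutions whose unary parts are all convex, and through
Proposition~\ref{prop:clauses}. We have not been able to remove this restriction.

\begin{problem}
Is every tractable finite-valued language solvable in almost-linear time? Is the same true
for every valued constraint language that satisfies the bounded width condition
of~\cite{tz15}?
\end{problem}

\end{document}
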